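\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\ord}{ord}

\title[Galois orbits of quadratic PCF functions]{Galois orbits of quadratic post-critically finite rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P05 (primary), 37P15, 37P20, 37P45, 11G50 (secondary)}

\begin{document}

\begin{abstract}
We prove that a quadratic post-critically finite (PCF) rational map whose field of moduli has degree $D$ has at most $C(\log 2D)^C$ post-critical points, where $C$ is an absolute constant. So the Galois orbit of such a map grows faster than any power of the size of its post-critical set. This is a dynamical analog of Siegel's lower bound for the degree of a singular modulus. We also give a sharp logarithmic bound for the preperiods of the critical points.
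\end{abstract}

\maketitle

keywords: PCF, post-critically finite, quadratic rational maps, Galois orbits, lifts of Frobenius

\section{Introduction}\label{sec:intro}

Let $\phi(z)\in\overline\QQ(z)$ have degree $2$, and write $\phi^n$ for its $n$-th iterate. The conjugacy class of $\phi$ under $\mathrm{PGL}_2$ is determined by the first two symmetric functions $\sigma_1,\sigma_2$ of the three fixed point multipliers~\cite{milnrat}. The field $\QQ(\sigma_1,\sigma_2)$ is the \emph{field of moduli} of $\phi$. Its degree is the number of Galois conjugates of the class.

\begin{define}
The \emph{post-critical set} of $\phi$ consists of the points $\phi^n(\gamma)$ with $n\geq1$ and $\gamma$ a critical point. The map is \emph{post-critically finite} (PCF) if this set is finite.
\end{define}

Silverman~\cite{MdADS} proposed that PCF maps play the role of elliptic curves with complex multiplication. Benedetto, Ingram, Jones, and Levy~\cite{BIJL} showed that quadratic PCF maps have bounded height, so only finitely many classes have a field of moduli of given degree. This corresponds to Heilbronn's theorem that class numbers tend to infinity. Lukas, Manes, and Yap~\cite{LMY} then solved the analog of the class number one problem by listing the quadratic PCF maps over $\QQ$.

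For larger fields, a census depends on knowing how complicated the critical orbits can be. On the CM side the answer is Siegel's theorem, which bounds the degree of a singular modulus from below in terms of its discriminant. Our main result is a bound of this kind.

\begin{thm}\label{main}
There is an absolute constant $C$ such that a quadratic PCF map whose field of moduli has degree $D$ has at most $C(\log 2D)^C$ post-critical points.
\end{thm}

In other words, there is an absolute $c>0$ such that a quadratic PCF map with $N$ post-critical points has at least $\frac12\exp(cN^c)$ pairwise non-conjugate Galois conjugates.

We know of no earlier lower bound that is more than polynomial in $N$, even for the polynomials $z^2+c$. Potential theory gives $O(D\log D)$ preperiodic points in a field of degree $D$ for a fixed map~\cite{Baker}; see also~\cite{Ben}. For $z^2+c$, factoring the defining equations $2$-adically gives a degree that is exponential in the preperiod but only linear in the period~\cite{BEK,BFKP}. Habegger and Schmidt~\cite{HS} find the same contrast for preperiodic points of a class of PCF polynomials. There it is unavoidable, since a point of period $n$ for $z^2$ can have degree $n$.

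The difficulty in Theorem~\ref{main} therefore lies in the periods. For preperiods we get the exact rate of growth.

\begin{thm}\label{tails}
In the situation of Theorem~\textup{\ref{main}}, each critical point lands on a cycle after at most $\log_2D+C$ iterations.
\end{thm}

This is sharp up to the value of $C$, because for $\phi(z)=z^2+c$ the relation $\phi^m(0)=-\phi^{m-1}(0)$ has degree $2^{m-1}$ in $c$.

Both proofs start from the fact that a quadratic PCF map reduces to the Frobenius map at a positive proportion of the places above $2$. At these places, moving one step along a cycle agrees with Galois conjugation after reduction. We use this congruence in an interpolation determinant, following the work of Dobrowolski~\cite{Dob} and Amoroso and David~\cite{AD} on Lehmer's problem. The argument is outlined at the start of Section~\ref{sec:curve}.

\section{Background}\label{sec:bg}

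We write $h$ for the logarithmic Weil height. The letter $C$ denotes an absolute constant that may change from one occurrence to the next.

A quadratic map with two distinct fixed points of multipliers $a$ and $b$ is conjugate to
\[
\phi_{a,b}(z)=\frac{z(z+a)}{bz+1},\qquad ab\neq1,
\]
with these points at $0$ and $\infty$~\cite{milnrat}. The third fixed point is $(1-a)/(1-b)$, with multiplier $(2-a-b)/(1-ab)$. The finite critical points are the roots $c$ of $bz^2+2z+a$, and $\phi_{a,b}(c)=-c^2$. We will often use the identity
\begin{equation}\label{taylor}
\phi_{a,b}(z+\tau)-\phi_{a,b}(z)=\frac{\tau\left((bz+1)\tau+bz^2+2z+a\right)}{(bz+1)(bz+b\tau+1)}.
\end{equation}

We need three results from complex dynamics.

\begin{thm}[{Fatou; see \cite[\S\S8, 10, 14]{milnor}}]\label{fatou}
Each attracting cycle with nonzero multiplier attracts a critical point with infinite orbit, and so does each cycle of attracting petals of a parabolic cycle. Every nonzero multiplier of a PCF map has absolute value greater than $1$.
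\end{thm}

\begin{thm}[{Thurston; see \cite{DH,Ep1}}]\label{thurston}
Let $q\neq0$ be a meromorphic quadratic differential on $\PP^1$ with at most simple poles. If $\psi_*q=q$ for a rational map $\psi$ of degree at least $2$, then $\psi$ is a Latt\`es map, and in particular is PCF.
\end{thm}

\begin{thm}[{Bousch \cite{Bousch}}]\label{bousch}
The points of exact period $n$ of $z^2+c$ form one Galois orbit over $\CC(c)$.
\end{thm}

The next two lemmas are also known. The basis in the first is of the type used in~\cite{Baker}, and the second is an interpolation estimate as in~\cite{CP}.

\begin{lem}\label{basis}
Let $\psi=\phi_{a,b}$. For $\epsilon\in\{0,1\}^k$, put $m_\epsilon(z)=\prod_{0\le i<k}\psi^i(z)^{\epsilon_i}$. After multiplication by the product of the denominators of the $\psi^i$, these functions form a basis for the polynomials of degree less than $2^k$.
\end{lem}

\begin{proof}
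The resulting polynomials have degree at most $2^k-1$. They are independent by induction on $k$, because $1$ and $z$ are independent over the field generated by $\psi(z)$.
\end{proof}

\begin{lem}\label{interp}
Let $S$ be a set of isolated common zeros of some polynomials of degree at most $t$ on $\CC^N$. Then every function on $S$ is the restriction of a polynomial of degree at most $N(t-1)$.
\end{lem}

\begin{proof}
Taking generic combinations, we may assume there are $N$ polynomials $g_i$. Write $g_i(z)-g_i(w)=\sum_jg_{ij}(z,w)(z_j-w_j)$ and $\Delta=\det(g_{ij})$. Let $R$ be the local algebra of the $g_i(w)$ at $p\in S$. The element $\Delta(p,w)$ generates the socle of $R$~\cite{Wiebe}, so some linear form $\ell$ on $R$ does not kill it. For $p'\in S\setminus\{p\}$ some $p'_j-w_j$ is a unit of $R$, so $\Delta(p',w)=0$ in $R$ by Cramer's rule. Hence $\ell(\Delta(z,\cdot))$ vanishes on $S\setminus\{p\}$ but not at $p$.
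\end{proof}

The first inequality below is due to Benedetto, Ingram, Jones, and Levy~\cite{BIJL}. The second shows that one attracting fixed point forces purely inseparable reduction. For polynomials, compare~\cite{Ep3}.

\begin{lem}\label{local}
Suppose that $\phi_{\alpha,\beta}\in\CC_p(z)$ is PCF and $0<|\alpha|<1$. Then $|\alpha|\geq|4|$, so $p=2$, and $|\beta|\leq|\alpha|^{1/4}$.
\end{lem}

\begin{proof}
Put $r=|\alpha|$ and $R=\min(r^{1/2},1/|\beta|)$. If $0<|z|<R$, then
\[
|\phi_{\alpha,\beta}(z)|=|z|\,|z+\alpha|<\min(|z|,r).
\]
So the only possible preperiodic points with $|z|<R$ are $0$ and $-\alpha$.

If $\beta\neq0$, the two critical values are distinct and have product $\alpha^2/\beta^2$. Therefore $r^2/|\beta|^2\geq R\min(r,R)$. This is impossible if $R=1/|\beta|$, and it gives $|\beta|\leq r^{1/4}$ otherwise.

If $r<|4|$, then $|\alpha\beta|<|4|$, so there is a critical point of absolute value $r/|2|$. Its image has absolute value $r^2/|4|<r<R$, a contradiction.
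\end{proof}

By Theorem~\ref{fatou} and Lemma~\ref{local}, every fixed point multiplier of a quadratic PCF map has height at most $\log4$.

We now fix a quadratic PCF map $\phi$ for the rest of the paper. It has three distinct fixed points, and at most two are post-critical. So we may assume that $\phi=\phi_{\alpha,\beta}$ and that $\infty$ is not post-critical. Since $h(\alpha),h(\beta)\leq\log4$, all preperiodic points of $\phi$ have height at most $C$. We use the following notation.

\medskip
\begin{tabular}{ll}
$\gamma_1,\gamma_2$ & The critical points of $\phi$.\\
$K$, $D$ & The field $\QQ(\alpha,\beta,\gamma_1,\gamma_2)$ and its degree.\\
$m$ & The least $m\geq0$ with $\phi^m(\gamma_1)$ and $\phi^m(\gamma_2)$ both periodic.\\
$\xi_j$, $\eta_j$ & $\phi^{m+j}(\gamma_1)$ and $\phi^{m+j}(\gamma_2)$, extended periodically to $j\in\ZZ$.\\
$n$, $n'$ & The exact periods of $\xi_0$ and $\eta_0$, numbered so that $n\geq n'$.\\
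$L$ & Any quantity of the form $C(\log 2D)^C$.
\end{tabular}
\medskip

The field $K$ has degree at most $12$ over the field of moduli, so it suffices to prove both theorems with this value of $D$.

Let $\OO$ be the ring of integers of $\CC_2$, let $W\subset\OO$ be the ring of Witt vectors of $\overline\FF_2$, and denote reduction by a bar. If $|a|,|b|<1$ in $\CC_2$, then $\phi_{a,b}$ has good reduction equal to $z^2$. By~\eqref{taylor} it strictly decreases distances within each residue class of $\OO$. For $\zeta\in\overline\FF_2$, Hensel's lemma gives a series
\[
\pi_\zeta\in W[[a,b]]
\]
whose value is the unique periodic point of $\phi_{a,b}$ with residue $\zeta$. Its exact period is $[\FF_2(\zeta):\FF_2]$. These are the dynamical Teichm\"uller lifts of~\cite{MS}. Points outside $\OO$ are attracted to $\infty$. So if $|\alpha|,|\beta|<1$ under an embedding of $K$, then the critical orbits of $\phi$ lie in $\OO$.

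\begin{prop}\label{good}
There are absolute constants $\theta>0$ and $\rho_0<1$, and a Galois-stable set of at least $\theta D$ embeddings $K\to\overline\QQ_2$, each of which has $|\alpha|,|\beta|\leq\rho_0$ and ramification index at least $2^m/C$.
\end{prop}

\begin{proof}
We first show that some fixed point multiplier has height at least an absolute constant $h_0>0$. Suppose all three have height at most $h_0$. Then under at least half of the complex embeddings, all three have absolute value at most $e^{6h_0}$. The real part of the index formula $\sum1/(1-\lambda)=1$ reads
\[
\sum_\lambda\frac{|\lambda|^2-1}{|1-\lambda|^2}=1 .
\]
So one multiplier satisfies $|1-\lambda|^2\leq3(e^{12h_0}-1)$ under at least a sixth of the complex embeddings. For small $h_0$ this contradicts $h(1-\lambda)\leq h_0+\log2$.

Let $h(\lambda)\geq h_0$. By Theorem~\ref{fatou} and Lemma~\ref{local}, the height $h(1/\lambda)$ is the mean of $\log^+|1/\lambda|$ over the $2$-adic embeddings, and each term is at most $\log4$. So $|\lambda|\leq e^{-h_0/2}$ for a proportion at least $2\theta:=h_0/(2\log4)$ of them. For these, Lemma~\ref{local} bounds all three multipliers by $\rho_0:=e^{-h_0/8}$.

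If $m=0$ we are done. Otherwise let $\gamma$ be a critical point of preperiod exactly $m$. Let $\tau_i$ be the difference between $\phi^i(\gamma)$ and the periodic point with the same image under $\phi^{m-i}$. Then $\tau_{m-1}$ is a nonzero element of $K$ of bounded height. Normalize the valuation by $v(2)=1$. After discarding at most $\theta D$ embeddings we have $v(\tau_{m-1})\leq C$. All $v(\tau_i)$ are positive, since squaring is injective on $\overline\FF_2$, and \eqref{taylor} gives
\[
v(\tau_{i+1})\geq v(\tau_i)+\min\left(v(\tau_i),\log_2(1/\rho_0)\right).
\]
So the valuation at least doubles at all but $C$ steps, and $0<v(\tau_0)\leq C2^{-m}$.
\end{proof}

A ramification index is at most $D$, so Theorem~\ref{tails} follows.

We call the embeddings of Proposition~\ref{good} \emph{good}. The \emph{label} of a good embedding is the pair $(\bar\xi_0,\bar\eta_0)\in\overline\FF_2^{\,2}$. Let $A$ be the number of labels. Inertia does not change the label, so
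\begin{equation}\label{labels}
A\leq C2^{-m}D.
\end{equation}
The set of labels is stable under Frobenius, and $(\bar\xi_{j+1},\bar\eta_{j+1})=(\bar\xi_j^2,\bar\eta_j^2)$. Hence \emph{for every $j$, the residues of $(\xi_j,\eta_j)$ under the good embeddings are these same $A$ labels.}

\section{An auxiliary curve}\label{sec:curve}

The post-critical set has at most $2m+2n$ points, so it remains to prove that $n\leq L$. We may therefore assume, each time it is convenient, that $n$ exceeds a given quantity $L$. The argument has four steps.
\begin{enumerate}
\item The conjugates of the points $(\alpha,\beta,\xi_j,\eta_j)$ cluster $2$-adically. This places $\phi$ and its two cycles in a one-parameter family of small degree (Propositions~\ref{rank} and~\ref{curve}).
\item In that family the critical orbits meet the two cycles simultaneously at many points. This puts many pairs $(\xi_j,\eta_j)$ on a plane curve of degree at most $L$ (Proposition~\ref{plane}).
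\item Such a plane curve exists only if $\phi$ has a short critical relation or an automorphism (Section~\ref{sec:MM}).
\item The whole family inherits the relation or automorphism, and then its degree cannot be small (Sections~\ref{sec:special} and~\ref{sec:proof}).
\end{enumerate}

Let $U=\{(a,b):ab\neq1\}$ and $X=U\times\PP^1\times\PP^1$. Write $\psi=\phi_{a,b}$, $x_i=\psi^i(x)$, and $y_i=\psi^i(y)$. The map $F(a,b,x,y)=(a,b,x_1,y_1)$ is a finite endomorphism of $X$. Let $Z\subset X$ be the set of all Galois conjugates of the points
\[
P_j=(\alpha,\beta,\xi_j,\eta_j).
\]
Then $F(P_j)=P_{j+1}$, so $F(Z)=Z$.

For $t\geq3$, let $X_t$ be the open set where $x_t$ and $y_t$ are finite. We embed it in affine space by the $2t+4$ functions $a,b,x_0,\dots,x_t,y_0,\dots,y_t$. Over $U$ the image is defined by the cubic equations
\begin{equation}\label{cubics}
x_{i+1}(bx_i+1)=x_i(x_i+a),\qquad y_{i+1}(by_i+1)=y_i(y_i+a).
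\end{equation}
We write $\deg_t$ for degree in this embedding. Let $\mathcal P_t$ be the space of polynomials over $\QQ$ of degree at most $t$ in these $2t+4$ coordinates. Let $I_t$ be the subspace vanishing on $Z$, and put $H(t)=\dim\mathcal P_t/I_t$.

\begin{prop}\label{rank}
We have $H(t)\leq CAt^4$.
\end{prop}

\begin{proof}
Form the matrix whose rows are the values of the monomials at the points $\iota(P_j)$, for embeddings $\iota:K\to\overline\QQ$. Let $\Delta\neq0$ be a minor of size $H=H(t)\leq2^{3t+4}$. Every row has height at most $Ct^2$.

Fix an embedding $\omega$ of the Galois closure of $K$ into $\overline\QQ_2$. Let $H_\omega$ be the number of rows of $\Delta$ for which $\omega\iota$ is good. The mean of $H_\omega$ is at least $\theta H$. Such a row consists of the monomials evaluated at $(a,b,\pi_\zeta(a,b),\pi_{\zeta'}(a,b))$, where $(\zeta,\zeta')$ is a label and $|a|,|b|\leq\rho_0$. It therefore equals $\sum_{i,k}a^ib^kR_{\zeta,\zeta',i,k}$, where the vectors $R_{\zeta,\zeta',i,k}$ have entries in $W$ and depend only on their indices.

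Expand $\Delta$ multilinearly. A term vanishes if a vector is repeated, and at most $Au^2$ vectors have $i+k<u$. So at $\omega$ the trivial estimate for $\Delta$ improves by the factor $\rho_0^{u(H_\omega-Au^2)}$. With Hadamard's inequality at the infinite places, the product formula gives
\[
u\,(\theta H-Au^2)\log(1/\rho_0)\leq Ct^2H+\tfrac12H\log H\leq Ct^2H .
\]
Taking $u$ to be a large multiple of $t^2$ yields $\theta H\leq2Au^2$.
\end{proof}

Let $V_t$ be the closure in $X$ of the set of common zeros of $I_t$ in $X_t$. Then $Z\subset V_{t+1}\subset V_t$ and $F(V_{t+1})\subset V_t$. Components are taken over $\QQ$ unless we say otherwise.

\begin{lem}\label{degrees}
Suppose $2^t\geq A$, and put $t'=4t^2$. Let $Y_1,\dots,Y_s$ be distinct components of $V_t$, all of dimension $r$, which meet $Z$ and lie in $V_{t'}$. Then
\[
\sum_i\deg_tY_i\leq CAt^8\qquad\text{and}\qquad s\leq Ct^8 .
\]
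If $r=1$, a geometric component of degree $d$ has genus at most $t'd+1$.
\end{lem}

\begin{proof}
Cut $\bigcup Y_i$ with a generic linear space of codimension $r$. We obtain $\sum\deg_tY_i$ isolated zeros of the system formed by $I_t$, the equations~\eqref{cubics}, and the linear equations. By Lemma~\ref{interp}, they impose independent conditions on $\mathcal P_{t'}\otimes\CC$. Since $I_{t'}$ vanishes on them, their number is at most $H(t')\leq CAt^8$.

For the genus we use Castelnuovo's argument. By the independence just shown, the Hilbert function of the curve increases by at least $d$ in each degree $l\geq t'$. So it is at least $(l-t')d$, while it is at most $ld+1-g$ for large $l$.

It remains to show that $\deg_tY_i\geq A$. The component $Y_i$ contains all conjugates of some $P_j$. So its reduction modulo $2$ contains the $A$ points with $a=b=0$ and $(x_0,y_0)$ a label. By B\'ezout's theorem, the components of the intersection of this reduction with $\{a=b=0\}$ have total degree at most $\deg_tY_i$. If the $A$ points are isolated in the intersection, we are done. Otherwise there is a component of positive dimension on which $x_t=x_0^{2^t}$ and $y_t=y_0^{2^t}$, and its degree is at least $2^t\geq A$.
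\end{proof}

The next proof begins with a descending chain argument of the kind used in zero estimates~\cite{Phi}. The degree of a function on a curve over $\QQ$ counts its poles on all geometric components.

\begin{prop}\label{curve}
Either $n\leq L$, or there are a smooth projective curve $\cC$, irreducible over $\QQ$, and functions $a,b,x,y,c_1,c_2$ on $\cC$ with the following properties.
\begin{enumerate}
\item[(a)] The pair $(a,b)$ is not constant, and $c_1,c_2$ are the critical points of $\psi=\phi_{a,b}$. The points $x$ and $y$ are periodic for $\psi$, and $x$ has exact period $n$.
\item[(b)] The degrees of $a,b,c_1,c_2$ and of all $x_j,y_j$ are at most $LA$. So is the sum of the genera of the geometric components of $\cC$.
\item[(c)] There is a set $J\subset\{0,\dots,n-1\}$ with $|J|\geq n/L$ such that, for $j\in J$, each of the $D$ conjugates of $(\alpha,\beta,\xi_j,\eta_j,\gamma_1,\gamma_2)$ is the value of $(a,b,x,y,c_1,c_2)$ at a point of $\cC$.
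\item[(d)] The multiplier $\lambda$ of $x$ is either zero or of degree at least $nA/2$.
\end{enumerate}
\end{prop}

We choose one point in (c) for each conjugate, and call these the \emph{marked points of index $j$}. There are $|J|D\geq nD/L$ marked points in all.

\begin{proof}
\emph{A periodic subvariety.} Let $r(t)$ be the largest dimension of a component of $V_t$ that meets $Z$. This is a nonincreasing function with values between $0$ and $4$. Put $t_0=\lceil C\log2D\rceil$ and $t_{i+1}=Ct_i^8$, with $C$ a large integer. For some $i\leq4$ we have $r(t_i)=r(t_{i+1})$. Call this value $r$, and put $t=t_i\leq L$.

Let $Y$ be an $r$-dimensional component of $V_{t_{i+1}}$ that meets $Z$. For $0\le j\leq t_{i+1}-t'$, the variety $F^j(Y)$ has dimension $r$, meets $Z$, and lies in $V_{t'}$. It is therefore a component of $V_t$. By Lemma~\ref{degrees}, two of these varieties coincide. After replacing $Y$ by an image under $F$, we have
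\[
P_0\in Y,\qquad F^\ell(Y)=Y\ \text{ with }1\le\ell\leq L,\qquad \deg_tF^j(Y)\leq\delta:=CAt^8\ \text{ for all }j .
\]
Our choice of $t_0$ ensures that $\delta<2^t$.

A fiber of $Y\cap X_t\to U$ of positive dimension would have degree at least $2^t$. So $Y$ is generically finite over its image in $U$, and $F^\ell$ permutes the geometric generic fiber. Hence $x$ and $y$ are periodic on $Y$, the map $Y\to U$ is finite, and $F^j:Y\to F^j(Y)$ is an isomorphism.

If $r=0$, then $Y$ is the Galois orbit of $P_0$ and has at most $D$ points. It has at least $n/\ell$ points over each conjugate of $(\alpha,\beta)$, and there are at least $D/2$ conjugates. So $n\leq2\ell$.

If $r=2$, then $Y\to U$ is finite and surjective. The generic polynomial $z^2+az$ has no parabolic cycle. So the periodic loci are \'etale over the generic point of the line $b=0$, and $x$ keeps its generic exact period there. That period is a multiple of $n$. The family $z^2+az$ is a quadratic base change of $z^2+c$, so Theorem~\ref{bousch} gives $\delta\geq2^{n-2}$. Again $n\leq L$.

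\emph{Properties \textup{(a)--(c)}.} We may now assume that $Y$ is a curve. Marking a critical point $c_1$ of $\psi$ gives an \'etale double cover of $Y$. It contains $(P_j,\gamma_1)$ whenever $\ell\mid j$. One component of the cover contains at least half of these points with $0\leq j<n$, and we take $\cC$ to be its smooth projective model. This gives (c). The functions $a,b,x_j,y_j$ are coordinates on $F^j(Y)$, so (b) follows from Lemma~\ref{degrees} and the Riemann--Hurwitz formula. The function $x_n-x$ has degree at most $LD$ and vanishes at all marked points. So it is zero, and (a) holds.

\emph{Property \textup{(d)}.} We have $\lambda=\prod_{j<n}N_j/(bx_j+1)^2$, where $N_j=bx_j^2+2x_j+a$. Consider the closure of $Y\cap X_t$ in affine space over $\ZZ_2$, a flat scheme of dimension two. Each label defines a point $z$ of its special fiber, with $a=b=0$. Every $N_j$ is regular at $z$ and vanishes there. By Krull's principal ideal theorem, $N_j$ vanishes either at a point of $Y(\overline\QQ_2)$ reducing to $z$, or on a geometric component of the special fiber through $z$.

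We claim that the second case occurs for at most $\delta$ pairs $(j,z)$. A component through $z$ is not contained in $\{a=b=0\}$, because $x$ and $y$ are periodic on it. So the number of labels on it is at most its degree. If both $N_i$ and $N_j$ vanish on it, then $b\neq0$ and $x_i=x_j$ on it. Evaluating at $z$ gives $i\equiv j\pmod n$. This proves the claim, and so $\lambda$ has at least $nA-\delta\geq nA/2$ zeros, counted with multiplicity.
\end{proof}

\begin{prop}\label{plane}
Either $n\leq L$, or some plane curve of degree at most $L$ contains $(\xi_i,\eta_i)$ for at least $n/L$ values of $i$ among $n$ consecutive integers.
\end{prop}

\begin{proof}
Work over $\QQ(\cC)$, and put
\[
w=\left(\psi^m(c_1),\psi^m(c_2)\right),\qquad z_j=(x_{-j},y_{-j}).
\]
These agree at the $D$ marked points of index $j$. The coordinates of $w$ have degree at most $2^mLA$. By~\eqref{labels}, there is $L_1$ with $1\le L_1\leq L$ such that $a$, $b$, all $x_j$ and $y_j$, and the coordinates of $w$ have degree at most $L_1D$.

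Let $M=2^k$ and $T\leq M/2$. Let $R(u,v)$ be the row vector formed by the $M^2$ products $m_\epsilon(u)m_{\epsilon'}(v)$ from Lemma~\ref{basis}. Suppose that no nonzero polynomial of degree less than $M$ in each variable vanishes at all $z_j$ with $j\in J$. Then the rows $R(z_j)$ span the whole space. The partial derivatives of $R$ at $w$ of order less than $T$ give at most $T^2$ independent rows. Complete them by rows $R(z_j)$ to a square matrix with determinant $\Delta\neq0$.

The common pole divisor of a row $R(z_j)$ has degree at most $2kL_1D$. A derivative row is a vector of rational functions of $(a,b,w)$ of degree at most $CMT$ with a common denominator. Hence
\[
\deg\Delta\leq C_1L_1D\,(M^2k+MT^3)
\]
for an absolute $C_1\geq1$. At a marked point of index $j$ all entries are regular. By Taylor's formula, $R(z_j)$ agrees there to order $T$ with a combination of the derivative rows. So $\Delta$ has at least $(M^2-T^2)TD\geq\frac34M^2TD$ zeros.

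Take $T=\lceil4C_1L_1k\rceil$, with $k\ge1$ least such that $M\geq4C_1L_1T^2$. Then $M\leq L$ and $\deg\Delta\leq\frac12M^2TD$, a contradiction.

So a nonzero polynomial over $\QQ(\cC)$ of degree at most $2M$ vanishes at every $z_j$ with $j\in J$. Fix $j_0\in J$ and the marked point lying over $P_{j_0}$. Scale the polynomial so that it is regular and nonzero there, and specialize. The result vanishes at $(\xi_{j_0-j},\eta_{j_0-j})$ for all $j\in J$.
\end{proof}

\section{Periodic points on plane curves}\label{sec:MM}

Xie~\cite{Xie} proved the dynamical Manin--Mumford conjecture for periodic points of lifts of Frobenius; see also~\cite{MS}. We need a version for $(\phi,\phi)$ that is polynomial in the degree of the curve and uniform in $\phi$.

Fix one good embedding, and assume $n\geq3$. Since $\gamma_1+\gamma_2=-2/\beta$ and $\gamma_1\gamma_2=\alpha/\beta$ lie in $\OO$, we have
\[
\rho:=|\beta|=\max(|2|,|\alpha|,|\beta|)<1 .
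\]
Thus $\phi(z)\equiv z^2\pmod\beta$ as a power series. Put $\chi(z)=(z-\gamma_1)(z-\gamma_2)$, and write $o(1)$ for any element of absolute value less than $1$. For $z,\tau\in\OO$ and $i\geq2$, identity~\eqref{taylor} gives
\begin{equation}\label{steps}
\begin{aligned}
\phi(z+\beta\tau)-\phi(z)&=\beta^2\left(\tau^2+\chi(z)\tau+o(1)\right),\\
\phi(z+\beta^i\tau)-\phi(z)&=\beta^{i+1}\left(\chi(z)\tau+o(1)\right).
\end{aligned}
\end{equation}

\begin{prop}\label{MM}
Let $S\subset\OO^2$ be a set of pairs of periodic points of $\phi$ with distinct first coordinates. Suppose that $S$ lies on a curve of degree $d$ and that $|S|>Cd^C$. Then one of the following holds.
\begin{enumerate}
\item[(a)] At least $|S|/d$ of the pairs have the same second coordinate.
\item[(b)] Some $(\xi,\eta)\in S$ satisfies $\phi^{e'}(\eta)=\sigma(\phi^e(\xi))$, where $2^e,2^{e'}\leq d$ and $\sigma\in\mathrm{PGL}_2$ commutes with $\phi$.
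\end{enumerate}
\end{prop}

We will show that otherwise the curve looks like a conic at many $2$-adic scales, and that each such scale doubles the degree it needs.

Let $\Gamma$ be a nonzero polynomial in two variables over $\CC_2$, and let $B=z+\beta^i\OO^2$ be a bidisc. Scale $\Gamma(z+\beta^i\,\cdot\,)$ so that its largest coefficient is a unit. Let $\Gamma_B$ be its reduction, and put $d(B)=\deg\Gamma_B$. The number $d(B)$ depends only on $i$ and the absolute values of the Taylor coefficients of $\Gamma$ at $z$. It is positive exactly when $\Gamma$ has a zero in $B$. If $B'\subset B$ is a smaller bidisc, then $d(B')$ is at most the multiplicity of $\Gamma_B$ at the residue point of $B'$.

\begin{lem}\label{spread}
Let $\Gamma$ and a plane curve $\Lambda$ over $\OO$ have degree at most $d_1$. Let $\Theta:\Lambda\dashrightarrow\mathbb A^2$ be given by rational functions of degree at most $C2^k$ whose denominators do not vanish on $\Lambda(\OO)$. For all but $C2^kd_1^4$ of the smooth points of $\bar\Lambda$, the residue disc $\DD\subset\Lambda$ has the following property. If $\Gamma$ has a zero within $\rho^{k+1}$ of one point of $\Theta(\DD)$, then it has a zero within $\rho^{k+1}$ of each point of $\Theta(\DD)$.
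\end{lem}

\begin{proof}
Compose each of the at most $(d_1+1)^2$ Taylor coefficients of $\Gamma$ with $\Theta$. By B\'ezout's theorem, each composite has at most $C2^kd_1^2$ isolated zeros on $\Lambda$. On a residue disc containing none of these zeros, every composite has constant absolute value.
\end{proof}

\begin{lem}\label{halving}
Suppose that $\Gamma$ has a zero within $\rho^{k+1}$ of each point of a nonempty set $\mathcal T\subset\OO^2$. Let $\mathcal E\subset\{1,\dots,k-1\}$. Suppose that for all $j\in\mathcal E$ and $z\in\mathcal T$, the reduction of $\beta^{-j-1}(\mathcal T-z)\cap\OO^2$ contains infinitely many points of an irreducible conic. Then $\deg\Gamma\geq2^{|\mathcal E|}$.
\end{lem}

\begin{proof}
Let $j\in\mathcal E$, $z\in\mathcal T$, and $B=z+\beta^{j+1}\OO^2$. Since $j<k$, the polynomial $\Gamma_B$ vanishes on the conic, say to order $\nu$. Then $2\nu\leq d(B)$, and $\Gamma_B$ has multiplicity exactly $\nu$ at all but finitely many points of the conic. So there is $z'\in\mathcal T\cap B$ such that every smaller bidisc $B'$ about $z'$ has $d(B')\leq d(B)/2$. Do this for the elements of $\mathcal E$ in increasing order. The bidisc $B'$ of radius $\rho^{k+1}$ about the last point still has $d(B')\geq1$.
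\end{proof}

\begin{proof}[Proof of Proposition~\ref{MM}]
The residues of at least $|S|/d$ pairs lie on one irreducible curve $q(u,v)=0$ over $\overline\FF_2$, of degree at most $d$. We keep only these pairs. Periodic points are determined by their residues. So this curve is not a vertical line, and if it is a horizontal line then (a) holds.

Otherwise write $q(u,v)=q_1(u^{2^e},v^{2^{e'}})$, where both partial derivatives of $q_1$ are nonzero. Then $2^e,2^{e'}\leq d$, and $ee'=0$ because $q$ is not a square. Replace $q$ by $q_1$ and each pair by $(\phi^e(\xi),\phi^{e'}(\eta))$. The new pairs lie on a curve $\Gamma=0$ of degree at most $2d^2$. Put
\[
d_1=4d^2,\qquad k=3\lceil\log_2d_1\rceil+4 .
\]
Below we exclude at most $Cd^C$ pairs, so some pair $(\xi,\eta)$ remains. Let $(\zeta,\zeta')$ be its residue.

\medskip
\emph{Case 1: the curve $q=0$ is not the graph of an element of $\mathrm{PGL}_2(\FF_2)$.}
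Let $Q_j\in W[u,v]$ be a lift, of the same degree, of the polynomial whose coefficients are the $2^j$-th roots of those of $q$. Put $\Lambda=\{Q_k=0\}$ and $\Theta=(\phi^k,\phi^k)$. We require the following of our pair.
\begin{itemize}
\item The curve $q=0$ is smooth at $(\zeta,\zeta')$, with slope $s\neq0,\infty$.
\item The polynomial $\bar\chi$ vanishes at no $\zeta^{1/2^i}$ or $\zeta'^{1/2^i}$ with $0\le i\leq k$.
\item The point $(\zeta,\zeta')$ satisfies no nontrivial equation $l_0\zeta\zeta'+l_1(\zeta+\zeta')+l_2=0$ over $\FF_2$. (The components of these seven curves are horizontal lines, vertical lines, and graphs of elements of $\mathrm{PGL}_2(\FF_2)$.)
\item Lemma~\ref{spread} applies to the residue disc $\DD\subset\Lambda$ over $(\zeta^{1/2^k},\zeta'^{1/2^k})$.
\end{itemize}
The periodic preimage of $(\xi,\eta)$ under $\Theta$ is congruent modulo $\beta$ to a point of $W^2$. The disc $\DD$ contains a point of $W^2$ with the same residue, and $\beta$ divides $2$. By~\eqref{steps}, some point of $\mathcal T=\Theta(\DD)$ lies within $\rho^{k+1}$ of $(\xi,\eta)$. So $\Gamma$ has a zero within $\rho^{k+1}$ of every point of $\mathcal T$.

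Let $1\leq j<k$, and let $(u_j,v_j)$ be the image of a point of $\DD$ under $(\phi^{k-j},\phi^{k-j})$. As a power series on $\DD$, the function $Q_j(u_j,v_j)$ is congruent to $Q_k^{2^{k-j}}=0$ modulo $\beta$. So $Q_j(u_j,v_j)/\beta$ is integral and has constant residue on $\DD$. The function $u_j$ maps $\DD$ onto a full residue class. So for any $\tau\in\OO$ we may move the point of $\DD$ so that $u_j$ increases by $\beta\tau$. Then $v_j$ increases by $\beta(s_j\tau+o(1))$, where $\bar s_j=s^{1/2^j}$. By~\eqref{steps}, the point of $\mathcal T$ moves by
\[
\beta^{j+1}\left(\kappa\,(\tau^2+\chi(u_j)\tau)+o(1),\ \ \kappa'\,(s_j^2\tau^2+s_j\chi(v_j)\tau)+o(1)\right),
\]
where $\kappa$ and $\kappa'$ are units independent of $\tau$. The residues trace an irreducible conic unless $\bar s_j\bar\chi(\bar u_j)=\bar\chi(\bar v_j)$. Raised to the power $2^j$, this equation says that the linear form
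\[
l(P)=sP(\zeta)-P(\zeta')
\]
on quadratic polynomials kills $\chi_j=(z-\bar\gamma_1^{2^j})(z-\bar\gamma_2^{2^j})$.

This cannot happen for three consecutive values of $j$. Indeed, $l\neq0$ because $\zeta\neq\zeta'$. Also $\chi_j\neq\chi_{j+1}$, because $\bar\gamma_1$ has degree $n\geq3$ over $\FF_2$. If $l$ killed $\chi_j,\chi_{j+1},\chi_{j+2}$, its kernel would be stable under Frobenius, so $l$ would be a multiple of a form over $\FF_2$. But $l$ kills $(z-\zeta)(z-\zeta')$, which contradicts the third requirement.

Lemma~\ref{halving} now gives $d_1\geq2^{\lfloor(k-1)/3\rfloor}\geq2d_1$. So Case 1 does not occur.

\medskip
\emph{Case 2: the curve $q=0$ is the graph of an element of $\mathrm{PGL}_2(\FF_2)$.}
The fixed points of $\phi$ are $0$, $\infty$, and a point $z_3\equiv1\pmod\beta$. So the element lifts to a M\"obius map $\sigma$ that permutes them. Put $\tilde\phi=\sigma^{-1}\phi\sigma$. For each pair, $\sigma^{-1}(\eta)$ is the periodic point of $\tilde\phi$ with the same residue as $\xi$. If $\tilde\phi=\phi$, then (b) holds.

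Suppose $\tilde\phi\neq\phi$. We have $\tilde\phi(z)=z(\kappa z+\tilde\alpha)/(\kappa\tilde\beta z+1)$, where $\tilde\alpha$ and $\tilde\beta$ are two of the multipliers of $\phi$. The formula for the third multiplier shows that $\max(|2|,|\tilde\alpha|,|\tilde\beta|)=\rho$, and $\tilde\phi(z_3)=z_3$ gives $\kappa\equiv1\pmod\beta$. Hence $\tilde\chi=\tilde\phi'/\beta$ reduces to a nonzero polynomial of degree at most $2$.

Write $\tilde\phi=\phi+\varepsilon E$, where $0<|\varepsilon|\leq\rho$ and $E$ has Gauss norm $1$. The numerator of $E$ has degree at most $3$ and vanishes at $0$ and $z_3$. So
\[
\bar E=z(z+1)(e_1z+e_0),\qquad \bar E'=e_1z^2+e_0\neq0 .
\]
In the coordinates $(u,w)$ defined by $v=u+\varepsilon w$, the map $(\phi,\tilde\phi)$ becomes
\[
G(u,w)=\left(\phi(u),\ E(u)+\beta\Psi(u,w)\right).
\]
Here $\Psi$ is a power series with coefficients in $\OO$, convergent on $\OO^2$, and $\partial_w\Psi=\tilde\chi(u)+o(1)$. The map $G$ contracts the second coordinate by a factor at most $\rho$. So the periodic pairs $(\xi,\sigma^{-1}(\eta))$ and their periodic preimages have $w\in\OO$.

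We apply both lemmas in the coordinates $(u,\beta w)$, in which these pairs lie on a curve $\Gamma=0$ of degree at most $d_1$. Take $\Lambda=\{w=0\}$ and $\Theta=G^k$. Choose the pair so that Lemma~\ref{spread} applies to the disc $\DD$ over $\zeta^{1/2^k}$, and so that the reduction of $\chi\tilde\chi E'$ vanishes at no $\zeta^{1/2^i}$ with $0\le i\leq k$. By the contraction, some point of $\mathcal T=\Theta(\DD)$ lies within $\rho^{k+1}$ of our pair.

For $1\leq j<k$, let $(u_j,w_j)$ be the image of a point of $\DD$ under $G^{k-j}$. Move that point so that $u_j$ increases by $\beta\tau$. Then $w_j$ changes by $o(1)$. After one application of $G$, the point $(u,\beta w)$ has moved by
\[
\beta^2\left(\tau^2+\chi(u_j)\tau+o(1),\ \ E'(u_j)\tau+o(1)\right).
\]
Up to smaller terms, each further application multiplies this displacement by $\beta$ times the matrix $\left(\begin{smallmatrix}\chi&0\\E'&\tilde\chi\end{smallmatrix}\right)$, which has invertible reduction. So we obtain an irreducible conic for every $j$. Lemma~\ref{halving} gives $d_1\geq2^{k-1}$, a contradiction.
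\end{proof}

\section{Families with a critical relation}\label{sec:special}

A \emph{critical relation} for a quadratic map $\psi$ is an equation $\psi^i(c)=\psi^j(c')$, where $c$ and $c'$ are critical points and $(i,c)\neq(j,c')$. Its \emph{length} is $\max(i,j)$. In this section we work over $\CC$, and the fixed map $\phi$ plays no role.

\begin{prop}\label{special}
Let $a,b,x$ be meromorphic functions on a compact Riemann surface of genus $g$, with $(a,b)$ nonconstant and $ab\neq1$. Suppose that $\psi=\phi_{a,b}$ has three distinct fixed points and a critical relation of length less than $n$. Suppose that $x$ has exact period $n\geq3$ and nonconstant multiplier $\lambda$. If $a$, $b$, and all $x_j=\psi^j(x)$ have degree at most $\delta$, then
\[
\deg\lambda\leq2g+C\delta\log n .
\]
\end{prop}

We prove this by counting the zeros $p$ of $\lambda-1$. Because of the relation, no member of the family has two critical points with infinite and disjoint orbits. By Theorem~\ref{fatou}, no member has two attracting cycles with nonzero multipliers, or two cycles of attracting petals. We also note that $0<|\lambda|<1$ near $p$ along an open set of directions.

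\begin{lem}\label{cusp}
If $\lambda(p)=1$, then $(a(p),b(p))\in U$.
\end{lem}

\begin{proof}
Suppose not. If some fixed point multiplier has a pole at $p$, change the normal form so that the third multiplier $\mu$ has a pole of the highest order. Then $\mu(1-ab)=2-a-b$ shows that $1-ab$ is regular at $p$. So, up to exchanging $a$ and $b$, there are two cases.

In the first, $a$ has a pole and $b(p)=0$. If $b$ is not identically zero, then near $p$ the point $\infty$ is a second attracting cycle with nonzero multiplier. If $b=0$, then all finite cycles of $z^2+az$ repel for large $a$. Both are impossible.

In the second, $a$ and $b$ are regular and $\varepsilon=1-ab$ vanishes at $p$. Put $\omega=a(p)$. Suppose that $|\omega|\neq1$ or that $\ord_p(a-\omega)<\ord_p\varepsilon$. Then along all but finitely many directions one of $|a|,|b|$ lies in $(0,1)$, which is again impossible. So $a=\omega+O(\varepsilon)$ and $b^{-1}=\omega+O(\varepsilon)$.

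We now use the rescaling from~\cite{Ep2}. In the coordinate $w=-bz$ the map is
\[
w\mapsto b^{-1}w\left(1+\frac{\varepsilon}{w-1}\right),
\]
with critical points $1\pm\sqrt\varepsilon$. By induction their $j$-th iterates are
\[
\omega^j\left(1\pm s_j\sqrt\varepsilon+O(\varepsilon)\right),
\]
where $s_0=1$, and $s_{j+1}$ equals $s_j+1/s_j$ if $\omega^j=1$ and $s_j$ otherwise. The pairs $(\omega^j,\pm s_j)$ are all distinct, so there is no critical relation. This is a contradiction.
\end{proof}

Thus $\psi$ specializes at $p$ to a quadratic map $\psi_p$. The cycle of $x$ tends to a parabolic cycle $\Xi$. This is the only parabolic cycle of $\psi_p$, and it has one cycle of attracting petals. We call $p$ \emph{primitive} if $\Xi$ has period $n$, and \emph{satellite} otherwise.

\begin{lem}\label{satellite}
The sum of $\ord_p(\lambda-1)$ over the satellite points is at most $C\delta\log n$.
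\end{lem}

\begin{proof}
Let $\Xi$ have period $n/q$ with $q\geq2$, and let its multiplier have order $q_0$, which divides $q$. Then $x(p)$ has multiplicity $q_0+1$ as a fixed point of both $\psi_p^{nq_0/q}$ and $\psi_p^n$. Since $x$ has exact period $n$, it follows that $q_0=q$. The $q+1$ nearby fixed points of $\psi^n$ are then the points $x_{in/q}$ and one point $z$ of period $n/q$. In a local chart,
\[
\lambda-1=(\text{unit})\cdot(x-z)\prod_{0<i<q}(x-x_{in/q}),
\]
and $x-z$ vanishes to the same order as $x-x_{n/q}$. Write $\ord_p(x_i,x_j)$ for the order of contact of $x_i$ and $x_j$ in $\PP^1$. Applying the formula at each point of the cycle gives
\[
n\ord_p(\lambda-1)\leq4\sum_{i<j}\ord_p(x_i,x_j).
\]

We bound the right side as in~\cite{Baker}. Let $k=\lceil\log_2n\rceil$. By Lemma~\ref{basis}, the matrix $(m_\epsilon(x_j))$ has a nonzero $n\times n$ minor. Each of its $n$ rows has projective height at most $k\delta$. At a point over $U$, scale each row to be regular and nonzero. The rows are then the values of binary forms with regular coefficients at coprime coordinates for the $x_j$. So the scaled minor vanishes to order at least $\sum_{i<j}\ord_p(x_i,x_j)$. By the product formula, the sum of these numbers over $p$ is at most $nk\delta$.
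\end{proof}

The last lemma is an instance of Epstein's transversality theory~\cite{Ep1,BCT}. We give the proof in the form we need.

\begin{lem}\label{primitive}
At a primitive point, $\ord_p(\lambda-1)\leq\min(\ord_pda,\ord_pdb)$.
\end{lem}

\begin{proof}
At least one critical orbit of $\psi_p$ is infinite. If the relation involves both critical points, then both orbits are infinite. Otherwise one critical point $c$ lands on a cycle of period less than $n$, and the other has infinite orbit. In both cases the critical orbits avoid $\Xi$.

\emph{Step 1. Points of the critical orbits that agree at $p$ agree identically.}
Let $z\neq z'$ be two such points. Then $\psi^i(z)=\psi^i(z')$ identically for large $i$. In the first case this holds because a second, independent relation at $p$ would make the orbits finite. In the second case both points lie in the orbit of $c$, and the cycle in that orbit is not parabolic at $p$, so its points stay distinct. Passing to iterates, we may assume that $z\neq z'$ and $\psi(z)=\psi(z')$. Then $z(p)=z'(p)$ is a critical point of $\psi_p$, but neither $z$ nor $z'$ is identically critical. It follows that this critical point is periodic for $\psi_p$.

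So we are in the second case, and the cycle in the orbit of $c$ is attracting near $p$. Its multiplier vanishes wherever $0<|\lambda|<1$ near $p$, hence identically. Then $c$ belongs to this cycle, whose points stay distinct at $p$. This is a contradiction.

\emph{Step 2. A dimension count.}
Choose a finite set $B$, consisting of $\Xi$ and initial segments of the orbits of the critical values of $\psi_p$, so that exactly one point of $B$ has its image outside $B$. Let $B_0$ be the set of the other points. Consider pairs $(\dot\psi,v)$, where $\dot\psi$ is a first order deformation of $\psi_p$ among all quadratic maps and $v$ is a vector field on $B$. Write $\dot c$ for the induced velocity of a critical point $c$. Impose the $|B_0|+2$ equations
\begin{align*}
v(\psi_p(z))&=\psi_p'(z)v(z)+\dot\psi(z)&&\text{for noncritical }z\in B_0,\\
v(c)&=\dot c&&\text{for critical }c\in B_0,\\
v(\psi_p(c))&=\dot\psi(c)&&\text{for both critical points }c.
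\end{align*}

We claim that they are independent. A linear relation assigns a covector to each equation. For $z\in B_0$, let $\omega_z$ be minus the coefficient of $v(z)$ contributed by the equation for $z$ in the first two lines. Test the relation on $v=0$ and $\dot\psi=\psi_p'w$, where $w$ is a holomorphic vector field on $\PP^1$, so that $\dot c=-w(c)$. This gives $\sum_z\omega_z(w(z))=0$. Hence the $\omega_z$ are the residues of a quadratic differential $q$ with at most simple poles, all in $B_0$. The vanishing of the coefficients of $v$ shows that $\psi_{p*}q-q$ has poles only at the two critical values. These poles are simple, so $\psi_{p*}q=q$. The map $\psi_p$ is not PCF, so $q=0$ by Theorem~\ref{thurston}. The covectors in the first two lines therefore vanish. So do the last two, because the critical values are distinct.

The space of solutions thus has dimension $5+|B|-(|B_0|+2)=4$.

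\emph{Step 3. Five solutions.}
Infinitesimal conjugations give three independent solutions. Since $\Xi$ has multiplier $1$, there is a fourth with $\dot\psi=0$ and $v$ supported on $\Xi$.

Let $t$ be a local coordinate at $p$, and put $r=\min(\ord_pda,\ord_pdb)$. Apply $t^{-r}\partial_t$ to $\psi$ and to the critical orbits, and evaluate at $p$. By Step 1 this defines $\dot\psi$, and $v$ on $B\setminus\Xi$. Suppose that $\ord_p(\lambda-1)>r$. The identity
\[
(1-\lambda)\,\partial_tx=(\partial_t\psi^n)(x)
\]
then shows that the induced deformation of $\psi_p^n$ vanishes at $x(p)$. So the equations can also be solved along $\Xi$. This deformation changes the multiplier of one of the simple fixed points $0$ and $\infty$, so it is independent of the other four solutions. That contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{special}]
One of $da$ and $db$ is nonzero and has at most $2g-2+2\delta$ zeros. Add the bounds of Lemmas~\ref{satellite} and~\ref{primitive}.
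\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{tails} we have $m\leq L$. Suppose that $n$ exceeds each of the finitely many quantities $L$ that occur in the argument. Let $\cC$ and $\psi$ be as in Proposition~\ref{curve}. By Propositions~\ref{plane} and~\ref{MM}, one of the following holds:
\begin{enumerate}
\item $n'\leq L$;
\item $\phi^{m+e}(\gamma_1)=\phi^{m+e'}(\gamma_2)$, with $2^e,2^{e'}\leq L$;
\item $\phi$ commutes with a nontrivial element of $\mathrm{PGL}_2$.
\end{enumerate}
In each case we transfer the condition to $\psi$. By~\eqref{labels}, the functions $\psi^m(c_i)$ have degree at most $LD$, while there are at least $nD/L$ marked points.

In case (1), the function $y_{n'}-y$ vanishes at all marked points, so it is zero. Choose a residue class $j$ modulo $n'$ that contains at least $|J|/n'$ elements of $J$. Then $\psi^m(c_2)-y_{-j}$ has at least $nD/L$ zeros, so it is zero too. Hence $\psi^{m+n'}(c_2)=\psi^m(c_2)$.

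In case (2), the function $\psi^{m+e}(c_1)-\psi^{m+e'}(c_2)$ has degree at most $LD$ and vanishes at all marked points. So it is zero.

In case (3), the automorphism permutes the three fixed points nontrivially, so two multipliers of $\phi$ are equal. The corresponding multipliers of $\psi$ agree at all marked points, hence identically. So $\psi$ is conjugate to some $\phi_{a',a'}$. In the coordinate $s=(z+1)/(z-1)$ this map is $s\mapsto\kappa s+(1-\kappa)/s$, where $\kappa=(1+a')/2$ is nonconstant. The substitution $u=s^2$ semiconjugates it to
\[
u\mapsto\frac{(\kappa u+1-\kappa)^2}{u}.
\]
This map has the critical orbit $(\kappa-1)/\kappa\mapsto0\mapsto\infty\mapsto\infty$. Its three fixed points are distinct and rational in $\kappa$, so it has a normal form over $\QQ(\cC)$. The image of $x$ has exact period $n$ or $n/2$, and its multiplier is $\lambda$ or a square root of $\lambda$. We replace $\psi$ and $x$ by this map and this point. Degrees of functions change by a bounded factor.

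In all cases we now have a family over $\cC$ with a critical relation of length at most $L$ and a cycle of exact period $n$ or $n/2$. The multiplier of the cycle is not zero. Otherwise the cycle would contain a critical point, and the relation would make both critical points preperiodic. The family would then contain PCF maps with multipliers of unbounded height, contrary to Lemma~\ref{local}.

By Proposition~\ref{curve}(d), the multiplier has degree at least $nA/4$. The geometric components of $\cC$ are Galois conjugate, so each function has the same degree on all of them. Apply Proposition~\ref{special} to each component and add. By Proposition~\ref{curve}(b),
\[
nA/4\leq LA\log n .
\]
Hence $n\leq L$, and the post-critical set has at most $2m+2n\leq L$ points.
\end{proof}

\begin{remark*}
The proof leaves some questions open.
\begin{enumerate}
\item The exponent it gives in Theorem~\ref{main} is very large. Is the true bound $O(\log 2D)$? The examples after Theorem~\ref{tails} show that nothing smaller is possible.
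\item PCF polynomials of prime power degree are also lifts of Frobenius~\cite{Ep3}. Does Theorem~\ref{main} hold for them? One would have to exclude auxiliary varieties of dimension greater than one.
\item What can replace Proposition~\ref{good} when the degree is not a prime power?
\end{enumerate}
\end{remark*}

\end{document}
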